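\documentclass[reqno,oneside,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[left=3cm,right=3cm]{geometry}

\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Qb}{\overline{\mathbf Q}}
\newcommand{\Z}{\mathbf Z}
\newcommand{\N}{\mathbf N}
\newcommand{\A}{\mathbf A}
\renewcommand{\P}{\mathbf P}
\newcommand{\G}{\mathbb G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\setlist[enumerate]{label=(\arabic*)}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemme}[thm]{Lemma}
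\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcor}[bigthm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\begin{document}
\title{Common periodic points in the family of Markov surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An automorphism of one Markov surface acts on all of them. Given two such automorphisms with positive entropy and no common iterate, we describe the Zariski closure of their common periodic points in the total space of the family. It is a proper subvariety, and its components other than the Cayley cubic are characterized by their stabilizers. In the absence of symmetries, the periods of the common periodic points are bounded over all other parameters at once. We also find exactly which pairs have infinitely many common periodic points on a single surface, and we bound their number uniformly for the remaining pairs. The proof combines arithmetic equidistribution with Mahler's method.
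\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Markov surfaces $\cM_D=\{\kappa=D\}$, $D\in\C$, are the fibers of the polynomial
\[
\kappa=x^2+y^2+z^2-xyz
\]
on $\A^3$. Let $\Gamma\subset\Aut(\A^3)$ be generated by the permutations of the coordinates, the changes of two signs, and $s_z(x,y,z)=(x,y,xy-z)$. This group preserves $\kappa$ and restricts isomorphically onto $\Aut(\cM_D)$ for each $D$. Its quotient by the sign changes is $\PGL_2(\Z)$, so it acts on $\P^1(\R)$. A \emph{loxodromic} element $f$, that is one of positive entropy on the surfaces $\cM_D$, has an attracting fixed point $\xi(f)\in\P^1(\R)$. We write $\Per(f)$ for its set of periodic points in $\C^3$. An \emph{iterate} is a nonzero power.

\subsection{Unlikely intersections in the whole family}
Let $f,g\in\Gamma$ be loxodromic. The sets $\Per(f)$ and $\Per(g)$ are countable unions of curves in a threefold, so one expects them to meet only for a reason. One reason is the Cayley cubic $\cM_4$: it is a quotient of $\G_m^2$, and the images of the torsion points are periodic under all of $\Gamma$. We show that, up to finitely many points, the only other reason is symmetry.

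For a subvariety $Z\subset\A^3$, let $\Gamma_Z$ be the subgroup fixing $Z$ pointwise. Consider the points $\xi(\phi)$ and $\xi(\phi^{-1})$, where $\phi$ runs over those of $f,g$ that have no iterate in $\Gamma_Z$. Let
\[
r(Z)\in\{0,1,2,3,4\}
\]
be the number of $\Gamma_Z$-orbits in $\P^1(\R)$ that contain one of these points. An element of $\Gamma$ \emph{reverses} $f$ if it exchanges $\xi(f)$ and $\xi(f^{-1})$. A \emph{reflection} is an element of finite order with Jacobian $-1$.

\begin{bigthm}\label{A}
Let $f,g\in\Gamma$ be loxodromic with no common iterate. Let $Z\subset\A^3$ be an irreducible subvariety defined over $\Qb$ and not contained in $\cM_4$. Then $\Per(f)\cap\Per(g)\cap Z$ is Zariski dense in $Z$ if and only if both of the following hold.
\begin{enumerate}
\item $r(Z)\le\dim Z$.
\item If $Z$ is a curve, each of $f,g$ either has an iterate in $\Gamma_Z$ or is reversed by a reflection of $\Gamma$.
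\end{enumerate}
If \textup{(1)} fails, there is $\epsilon>0$ such that the points of $Z(\Qb)$ with $h_f+h_{f^{-1}}+h_g+h_{g^{-1}}\le\epsilon$ are not Zariski dense in $Z$.
\end{bigthm}

Here $h_f$ is the forward canonical height (\S\ref{sec:small}). The Zariski closure of $\Per(f)\cap\Per(g)$ is defined over $\Q$. Its components are therefore $\cM_4$ and the maximal subvarieties satisfying (1) and (2), and there are only finitely many of these. Since $r(\A^3)=4$, the closure is a proper subvariety. Its two-dimensional components other than $\cM_4$ are exactly the surfaces $Z$ such that $\Gamma_Z$ reverses both $f$ and $g$, or conjugates an iterate of $f$ to an iterate of $g$. Lemma~\ref{fixed} lists the surfaces that can occur.

\begin{bigcor}\label{B}
Let $f,g\in\Gamma$ be loxodromic. Suppose that neither is reversed by a reflection, and that no iterate of $f$ is conjugate in $\Gamma$ to an iterate of $g$. Then there is $N\geq1$ such that, for every $D\ne4$,
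\[
\Per(f)\cap\Per(g)\cap\cM_D=\Fix(f^N)\cap\Fix(g^N)\cap\cM_D .
\]
\end{bigcor}

The closest earlier result is due to Abboud \cite{Ab1}. For $D=0$ and $D=2-2\cos(\pi/q)$, he proved that two loxodromic automorphisms of $\cM_D$ with Zariski dense common periodic points have a common iterate. He conjectured this for all $D\neq4$, and obtained the transcendental parameters in \cite{Ab2}. For algebraic $D$, the conjecture is the case $Z=\cM_D$ of Theorem~\ref{A}.

For H\'enon maps, these questions go back to Dujardin and Favre \cite{DF}, who brought out the role of reversibility. Their dynamical Manin--Mumford conjecture was recently proved by Gauthier and Zhang \cite{GZ}. Abboud and Zhang \cite{AZ} bound the number of common periodic points in one-parameter families of H\'enon maps, under an assumption on the Jacobians that excludes pairs of conservative families. Theorem~\ref{A} is a statement of relative Manin--Mumford type. It is analogous to the theorem of Gao and Habegger \cite{GH} for abelian schemes, and to the conjecture of DeMarco and Mavraki \cite{DM} for endomorphisms of projective space.

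\subsection{For a fixed parameter}
Call a surface $\Pi\subset\A^3$ \emph{exceptional} for $(f,g)$ if it is a $\Gamma$-translate of the plane $\{x=0\}$ and $r(\Pi)=1$.

\begin{bigthm}\label{Cthm}
Let $f,g\in\Gamma$ be loxodromic with no common iterate. There are finitely many exceptional surfaces, and there is a constant $B=B(f,g)$ such that for every $D\in\C\setminus\{4\}$:
\begin{enumerate}
\item each exceptional surface contains infinitely many points of $\Per(f)\cap\Per(g)\cap\cM_D$;
\item at most $B$ points of $\Per(f)\cap\Per(g)\cap\cM_D$ lie outside the exceptional surfaces.
\end{enumerate}
\end{bigthm}

It is suggested in \cite[\S1.1]{Ab1} that infinitely many common periodic points should already force a common iterate. By Theorem~\ref{Cthm}, the counterexamples for $D\ne 4$ are precisely the pairs with an exceptional surface. Such pairs exist (Example~\ref{example}). The constants $\epsilon$, $N$ and $B$ given by our proofs are not effective.

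\subsection{Green forms}
The Green function $G_f$ is pluriharmonic where it is positive, and $2\partial G_f$ has a power series expansion $\omega_f$ at infinity. On a variety of dimension $d$ with many points of small height, equidistribution yields a linear relation among $d+1$ such forms. We prove that, when $D\neq 4$, every relation comes from an element of $\Gamma$ (Theorem~\ref{indep}).

The tool for this is Mahler's method, which was applied to B\"ottcher coordinates by Becker and Bergweiler \cite{BB} and by Xie \cite{Xie2}. Gauthier and Zhang \cite{GZ} already combine it with equidistribution, over the function field of a curve. Here the dynamical degrees are irrational and may be multiplicatively independent, the parameter varies, and $Z$ need not be a curve. For these reasons we apply the method to the forms $\omega_f$, on tensor products of tangent spaces.

\subsection{Plan of the paper}
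Sections \ref{sec:group} and \ref{sec:green} describe $\Gamma$ and construct $G_f$ and $\omega_f$ on the whole threefold. Sections \ref{sec:inv} and \ref{sec:indep} are geometric and establish the independence of the Green forms. Section~\ref{sec:small} contains the arithmetic. Theorem~\ref{A} and Corollary~\ref{B} are proved in Section~\ref{sec:A}, and Theorem~\ref{Cthm} in Section~\ref{sec:C}.

\section{Automorphisms of the Markov surfaces}\label{sec:group}

\subsection{The group $\Gamma$}
The map $(a,b)\mapsto(a+a^{-1},\,b+b^{-1},\,ab+(ab)^{-1})$ identifies $\cM_4$ with the quotient of $\G_m^2$ by the inversion. Each $\gamma\in\Gamma$ lifts to a monomial map composed with a translation of order at most two. This gives the surjection $\gamma\mapsto\bar\gamma$ onto $\PGL_2(\Z)$. The Jacobian of $\gamma$ is $\det\bar\gamma$, and $\gamma$ multiplies the area form $dx\wedge dy\wedge dz/d\kappa$ of $\cM_D$ by this sign. We use the following facts.
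\begin{enumerate}[label=(F\arabic*)]
\item The restriction $\Gamma\to\Aut(\cM_D)$ is an isomorphism \cite{EH}, \cite[Theorem 3.1]{CL}.
\item A loxodromic element has no periodic curve in $\cM_D$ \cite[Corollary 3.4]{Can}, and its periodic points are Zariski dense in $\cM_D$ \cite{Xie1}.
\item If $f$ is loxodromic, $\xi(f)$ and $\xi(f^{-1})$ are conjugate quadratic irrationals, and the stabilizer of $\xi(f)$ in $\PGL_2(\Z)$ is infinite cyclic. Hence an element of $\Gamma$ fixing $\xi(f)$ either has trivial image or has a common iterate with $f$. An element sending $\xi(f)$ to $\xi(f^{-1})$ reverses $f$, and its image has order two.
\item A nontrivial element of finite order fixing a curve of some $\cM_D$ pointwise is a reflection. Indeed, it acts nontrivially on the normal line at a general point, so it does not preserve the area form.
\end{enumerate}
By the Lefschetz principle, the algebraic statements of this section hold over any algebraically closed field containing $\C$.

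Set
\[
L(x,y,z)=(x,z,xz-y),\qquad R(x,y,z)=(z,y,yz-x),
\]
so that $\bar L=\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$ and $\bar R=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. The transposition of $x$ and $y$ conjugates $L$ to $R$. A \emph{positive word} is a composition of $L$'s and $R$'s in which both letters occur. Every hyperbolic element of $\PSL_2(\Z)$ is conjugate to the image of a positive word. So every loxodromic element of $\Gamma$ has a positive power that is conjugate to a positive word.

\subsection{Fixed surfaces and fixed curves}

\begin{lemme}\label{fixed}
\begin{enumerate}
\item An irreducible surface $Z$ with $\Gamma_Z\ne1$ is a $\Gamma$-translate of $\{x=y\}$, of $\{2z=xy\}$, or of $\{x=2\cos\pi\rho\}$ with $\rho\in\Q\setminus\Z$.
\item Let $D\ne4$ and let $C\subset\cM_D$ be an irreducible curve. Suppose that $\Gamma_C$ has more than two elements and that one of them reverses a loxodromic element. Then $C$ lies in a $\Gamma$-translate $\Pi$ of $\{x=0\}$, and $\Gamma_C=\Gamma_\Pi$.
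\end{enumerate}
\end{lemme}

\begin{proof}
By (F2), $\Gamma_Z$ and $\Gamma_C$ contain no loxodromic element. Any other element of infinite order has an iterate conjugate to some $L^n$, $n\geq1$. On the plane $\{x=x_0\}$, the map $L$ is linear with determinant $1$ and trace $x_0$. So $\Fix(L^n)$ consists of the $x$-axis, some planes $\{x=2\cos\pi\rho\}$ with $\rho\in\Q\setminus\Z$, and some lines $\{x=\pm2,\ y=\pm z\}$, which lie in $\cM_4$.

This proves (1) if $\Gamma_Z$ has an element of infinite order. Otherwise it contains a reflection, whose image in $\PGL_2(\Z)$ is conjugate to that of $s_z$ or of the transposition of $x,y$. These two maps and the sign changes act by signed permutations in the coordinates $(x,y,2z-xy)$, and preserve the last one up to sign. Thus $Z$ is a translate of $\{x=0\}$, $\{y=0\}$, $\{x=\pm y\}$ or $\{2z=xy\}$, which gives (1).

In (2), the group $\Gamma_C$ is infinite by (F4). As $\Gamma$ is virtually free, we may assume that $L^n\in\Gamma_C$. Then $C$ lies in a plane $\Pi=\{x=x_0\}$ with $x_0^2\ne4$. Two parabolic elements with distinct fixed points generate a group containing a loxodromic element, so all of $\Gamma_C$ fixes the fixed point of $\bar L$. The stabilizer of this point is generated by $L$, $s_z$ and the sign changes; it sends $x$ to $\pm x$ and is linear in $(y,z)$. Hence $\Gamma_C$ acts on $\Pi$ by isometries of the nondegenerate form $y^2+z^2-x_0yz$. The curve $C$ either spans $\Pi$ or is an isotropic line, and in both cases an isometry fixing $C$ pointwise is the identity. So $\Gamma_C=\Gamma_\Pi$. The reversing element has Jacobian $-1$ by (F4), so it sends $x$ to $-x$. Thus $x_0=0$.
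\end{proof}

\subsection{The fundamental group}
The following known property (compare \cite{CL}) distinguishes $\cM_4$ from the other surfaces.

\begin{lemme}\label{pi1}
If $D\ne4$, the surface $\cM_D$ is normal and its smooth locus is simply connected.
\end{lemme}

\begin{proof}
The only singularity is the origin, when $D=0$. The fibers of $x\colon\cM_D\to\A^1$ are reduced conics, and the general one is a copy of $\C^\times$. By \cite[Lemma 1.5]{Nori}, the fundamental group of the smooth locus is generated by that of a general fiber. It is therefore generated by a small loop around the line $\{X=T=0\}$ of the triangle at infinity of $\overline{\cM_D}\subset\P^3$. The affine line $\{x=2,\ y-z=\sqrt{D-4}\}$ lies in the smooth locus, and its closure crosses $\{X=T=0\}$ transversally at a smooth point of the triangle. The loop can be contracted along this affine line.
\end{proof}

\section{Dynamics at infinity}\label{sec:green}

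In this section $f$ is a positive word of length $\ell$, and $A$ is its matrix, which has positive entries. Let $\lambda>1$ be the spectral radius of $A$, and let $(\alpha,\beta)$ be a positive left eigenvector. Write $(x_n,y_n,z_n)=f^n(x,y,z)$.

\subsection{Green functions on the threefold}
Let $k$ be either $\C$ or a non-archimedean valued field, and let $\|\cdot\|$ be the maximum norm. Put
\begin{align*}
V&=\{|x|,|y|>3,\ |z-xy|<|xy|/2\}, & b(p)&=\log^+\|p\|+1 &&\text{if } k=\C,\\
V&=\{|x|,|y|>1,\ |z-xy|<|xy|\}, & b(p)&=\log^+\|p\| &&\text{otherwise},
\end{align*}
and $g_n=\lambda^{-n}(\alpha\log^+|x_n|+\beta\log^+|y_n|)$. Escape regions like $V$ are classical \cite{Suto,Bow}. We need estimates that are uniform in $D$.

\begin{lemme}\label{green}
There is a constant $c$, depending only on $f$, such that $|g_{n+1}-g_n|\le c\lambda^{-n}b$ on $k^3$. Let $G_f=\lim g_n$. If the forward orbit of $p$ meets $V$, it is unbounded and $G_f(p)>0$. Otherwise $G_f(p)=0$ and $\log^+\|f^np\|\le c\,b(p)$ for all $n\ge0$. Over $\C$, the function $G_f$ is continuous and plurisubharmonic, and it is pluriharmonic on $\{G_f>0\}$.
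\end{lemme}

In the first case we say that $p$ \emph{escapes}.

\begin{proof}
Let $V'=\{|x|,|y|>3,\ |z|\ge|xy|/2\}$ over $\C$, and $V'=\{|x|,|y|>1,\ |z|\geq|xy|\}$ otherwise. Then $V\subset V'$, and both $L$ and $R$ map $V'$ into $V$. Over $\C$, put $S=4(|\kappa(p)|+9)^{1/2}$ and $T=\max(\|p\|,4^\ell S)$. Otherwise put $T=\max(\|p\|,1)$. Follow the orbit of $p$ letter by letter. We claim that it enters $V$ at most $\ell$ letters after its norm first exceeds $T$.

At that moment $|x|,|y|,|xy-z|\le T<|z|$, since $x$, $y$ and $xy-z$ are the coordinates of the previous point. In the non-archimedean case this puts the point in $V'$. The same holds over $\C$ if $|x|,|y|>3$. By symmetry, suppose that $|x|\le3$. The equation $y^2+z^2-xyz=\kappa(p)-x^2$ shows that
\[
\max(|y|,|z|)\ge S\quad\Longrightarrow\quad\min(|y|,|z|)\ge\tfrac14\max(|y|,|z|).
\]
The letter $L$ keeps $x$ and one of $y,z$. So we still have $|y|,|z|\ge S\ge12$ when the next letter $R$ is applied, and the image $(z,y,yz-x)$ lies in $V$. This proves the claim.

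We have $\log T=O(b(p))$, and each letter is a quadratic map. Hence, if $f^np\notin V$, both $\log^+\|f^np\|$ and $\log^+\|f^{n+1}p\|$ are $O(b(p))$. On $V$, the map $f$ acts on $(\log|x|,\log|y|)$ by the matrix $A$, exactly in the non-archimedean case and up to a bounded error over $\C$. The estimates follow. On $V$ we have $G_f=g_0>0$ in the first case. In the second, $|z|\ge|xy|/2$ gives $G_f\ge\alpha\log|x/2|+\beta\log|y/2|>0$ on $V$, and the $g_n$ are pluriharmonic there.
\end{proof}

\begin{lemme}\label{trop}
If $k$ is discretely valued, $|\kappa(p)|\le1$ and $\|p\|>1$, then $p$ escapes.
\end{lemme}

\begin{proof}
Put $s=\log^+|x|$ and $s'=\log^+|y|$. The numbers $z$ and $xy-z$ have sum $xy$ and product $x^2+y^2-\kappa(p)$. By the Newton polygon, $\log^+|z|$ and $\log^+|xy-z|$ are $s+s'$ and $|s-s'|$ in some order. Thus
\[
(\log^+|x|,\log^+|y|,\log^+|z|)=(|m_1|,|m_2|,|m_1+m_2|)
\]
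for a nonzero vector $m$ of rational slope. The same rule shows that $L$ and $R$ replace $m$ by $\bar Lm$ and $\bar Rm$. The eigenlines of $A$ are irrational, so $A^nm$ is unbounded.
\end{proof}

\subsection{The Green form}\label{sub:form}
Use the coordinates $u=1/x$, $v=1/y$ and $D=\kappa$. The function $\zeta=z/xy$ satisfies $\zeta(1-\zeta)=u^2+v^2-Du^2v^2$. Let $\cA$ be the ring of series $\sum_{i,j\geq0}c_{ij}u^iv^j$ with $c_{ij}\in\R[D]$ of degree at most $i+j$. We identify $\zeta$ with the root in $\cA$ whose constant term is $1$. The maps $L$ and $R$ preserve this branch, and send $(u,v)$ to $(u,uv/\zeta)$ and $(uv/\zeta,v)$. So $f$ is the monomial map of matrix $A$, multiplied by elements of $\cA$ with constant term $1$.

Put $\omega^{(n)}=\lambda^{-n}(\alpha\,dx_n/x_n+\beta\,dy_n/y_n)$. Then $\omega^{(1)}-\omega^{(0)}=d\psi$ for some $\psi\in\cA$ without constant term, and $\psi\circ f^n$ has order at least $2^n$ in $(u,v)$. The \emph{Green form} is
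\[
\omega_f=\lim_n\omega^{(n)}=\alpha\frac{dx}x+\beta\frac{dy}y+d\Big(\sum_{n\ge0}\lambda^{-n}\psi\circ f^n\Big).
\]
Its coefficients in the basis $du/u$, $dv/v$, $dD$ lie in $\cA$, and $f^*\omega_f=\lambda\omega_f$.

Let $\Omega\supset\C$ be a complete non-archimedean field in which $\C$ is trivially valued, and let $D\in\Omega$. The elements of $\cA$ converge on a small closed bidisc $\cB$ in the variables $(u,v)$, and $f(\cB)\subset\cB$. We view $\cB^*=\cB\setminus\{uv=0\}$ as an open subset of $\cM_D(\Omega)$. Every escaping orbit enters $\cB^*$. Hence the covector $\omega_f(p)=\lim\omega^{(n)}(p)$ on $\A^3$ is defined at every escaping point $p$.

From now on, $K$ is the function field of a complex curve, $w$ is a place of $K$ over $\C$, and $t\in K$ is a local parameter, so that $K_w=\C((t))$. If $p\in\A^3(K)$ escapes at $w$, we write $p^*\omega_f=(\omega_f(p)\cdot\frac{dp}{dt})\,dt$.

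\begin{lemme}\label{compare}
Let $p\in\A^3(K)$. If $p$ escapes at $w$, then $G_f(p(t))$ is at least a positive multiple of $\log|1/t|$ for small complex $t\neq0$, and the covector $2\partial G_f(p(t))$ has Laurent expansion $\omega_f(p)$. Otherwise $G_f(p(t))=o(\log|1/t|)$.
\end{lemme}

\begin{proof}
If $f^np\in V(K_w)$, then $f^np(t)\in V(\C)$ for small $t$, which gives the lower bound. The covectors $\omega^{(n)}(p(t))=2\partial g_n(p(t))$ converge locally uniformly on a punctured disc, so their Laurent coefficients converge. They also converge $t$-adically to $\omega_f(p)$, and the two limits agree. If $p$ does not escape, the points $f^np$ have poles of bounded order at $w$. Lemma~\ref{green} then gives $G_f(p(t))\le c'\lambda^{-n}\log|1/t|+O_n(1)$ for every $n$, with $c'$ independent of $n$.
\end{proof}

\begin{lemme}\label{dlog}
Let $D\in K$, let $p\in\cM_D(K)$ escape at $w$, and let $P\in\C[x,y,z]$ be nonconstant on $\cM_D$. Then $P(f^np)\ne0$ for large $n$, and $\lambda^{-n}d\log P(f^np)$ converges coefficientwise to a nonzero multiple of $p^*\omega_f$.
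\end{lemme}

\begin{proof}
Let $(e_1,e_2)$ be the positive right eigenvector of $A$ with $\alpha e_1+\beta e_2=1$. Expand $P=\sum c_{ij}u^iv^j$ on $\cM_D$, with $c_{ij}\in K$ and $i,j$ bounded below. As $e_1/e_2$ is irrational, a unique nonzero term minimizes $\mu=ie_1+je_2$. Along a non-archimedean escaping orbit, $(\log|x_n|,\log|y_n|)=\lambda^nG_f\cdot(e_1,e_2)+O(1)$. So this term dominates:
\begin{equation}\label{lead}
P\circ f^n=c_{ij}\,x_n^{-i}y_n^{-j}(1+o(1)).
\end{equation}
At $p$, each Laurent coefficient of the vector $d_n=(d\log x_n,d\log y_n)$ eventually satisfies the recurrence $d_{n+1}=Ad_n$. Therefore $\lambda^{-n}d_n\to(e_1,e_2)\,p^*\omega_f$, and the limit in the statement is $-\mu\,p^*\omega_f$.

Suppose that $\mu=0$, that is $i=j=0$. By Lemma~\ref{trop}, the generic point of $\cM_D$ escapes for the valuations of $K(\cM_D)$ given by the three lines at infinity. By \eqref{lead}, $P\circ f^n$ has no pole along these lines for large $n$. It is then constant on $\cM_D$, a contradiction.
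\end{proof}

For an arbitrary loxodromic $f$, fix $\gamma\in\Gamma$ and $N\ge1$ such that $f_0=\gamma f^N\gamma^{-1}$ is a positive word, and set $G_f=G_{f_0}\circ\gamma$ and $\omega_f=\gamma^*\omega_{f_0}$. A point escapes if its forward orbit is unbounded. Any choice of $\gamma$ and $N$ will do, and in proofs we pass to $f_0$ without comment.

\section{Invariant subvarieties and foliations}\label{sec:inv}

\subsection{Products}
The base field is algebraically closed and contains $\C$. The next statement is in the spirit of \cite{MS}; for a H\'enon map and its inverse, see \cite[\S2]{GZ}.

\begin{prop}\label{prod}
Let $X=\cM_{D_1}\times\dots\times\cM_{D_k}$ with all $D_i\ne4$, and let $\phi=(f_1,\dots,f_k)$ with all $f_i$ loxodromic.
\begin{enumerate}
\item Let $W\subsetneq X$ be an irreducible $\phi$-invariant subvariety on which no projection $p_i$ is constant. Then there are $i\ne j$ and an isomorphism $\gamma\colon\cM_{D_i}\to\cM_{D_j}$ such that $\gamma f_i=f_j\gamma$ and $p_j=\gamma(p_i)$ on $W$.
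\item If $\phi^*$ extends to an endomorphism of a finite extension of the function field of $X$, this extension is trivial.
\end{enumerate}
\end{prop}

\begin{proof}
For a given $k$, (1) implies that $X$ has no periodic hypersurface. This implies (2). Indeed, the endomorphism is an automorphism for reasons of degree, so the branch locus of the extension is invariant and has no divisorial component. By purity, the normalization of $X$ in the extension is \'etale over the smooth locus of $X$. It has degree one by Lemma~\ref{pi1}.

We prove (1) by induction; the case $k=1$ is (F2). We may assume that $W$ dominates every product of $k-1$ factors. Over a general periodic point of such a product, the fiber of $W$ is a proper closed subset of the remaining factor, invariant under an iterate. It is finite by (F2). So the projection is generically finite, and it is birational by (2) for $k-1$. The polar locus of its inverse is an invariant hypersurface, hence is empty. By normality, the projection is an isomorphism.

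Apply this to the projections that forget $p_1$ and $p_k$. For every $q=(p_2,\dots,p_{k-1})$, the fiber of $W$ over $q$ is the graph of an isomorphism $\gamma_q\colon\cM_{D_1}\to\cM_{D_k}$. There are countably many isomorphisms by (F1), so $\gamma_q$ does not depend on $q$. Invariance of $W$ gives $\gamma f_1=f_k\gamma$.
\end{proof}

\subsection{Foliations and variation of the parameter}
The group $\Gamma$ acts on the union of the coordinate axes by signed permutations. After replacing a loxodromic $f$ by an iterate, we may assume that it has Jacobian $1$ and fixes the $z$-axis pointwise. For $s\ne0$, its trace on the tangent plane of $\cM_{s^2}$ at $(0,0,s)$ is
\[
\tau(s)=\Tr df_{(0,0,s)}-1\in\Z[s].
\]
\emph{This polynomial is not constant.} Indeed, $df_0$ is a signed permutation matrix fixing the $z$-axis, so $|\tau(0)|\le2$. The point $(0,0,2)\in\cM_4$ is the image of $(i,-i)\in\G_m^2$, where the quotient map is \'etale, so $|\tau(2)|=|\Tr\bar f|>2$.

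\begin{lemme}\label{fol}
Let $f$ be loxodromic and $D\ne4$.
\begin{enumerate}
\item No algebraic foliation of $\cM_D$ is $f$-invariant.
\item If $D$ is transcendental over $\Q$, no rational section $\delta$ of $T\A^3|_{\cM_D}$ with $d\kappa\cdot\delta=1$ is $f$-invariant.
\end{enumerate}
\end{lemme}

\begin{proof}
(1) We may work over $\C$. By \cite[Corollaire 1.3]{CF}, a birational surface map with exponential degree growth that preserves a foliation lifts, through a generically finite dominant rational map, to an automorphism of a compact complex torus or to a monomial map of $\G_m^2$. By Proposition~\ref{prod}(2), this rational map is birational. As $\cM_D$ is rational, $f$ is birationally conjugate to a monomial map. Neither map has a periodic curve, so the conjugacy and its inverse are regular. Thus $\cM_D\simeq\G_m^2$, against Lemma~\ref{pi1}.

(2) By (F2), $\delta$ is regular. Modulo $\epsilon^2$, the map $p\mapsto p+\epsilon\delta(p)$ is then an isomorphism from $\cM_D$ to $\cM_{D+\epsilon}$ that commutes with $f$. Let $s^2=D$. Since $s$ is transcendental, $\tau(s)\ne2$, so the fixed point $(0,0,s)$ has a unique first order deformation as a fixed point. It is therefore sent to $(0,0,s+\epsilon/2s)$. Comparing traces gives $\tau'(s)=0$, which is impossible.
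\end{proof}

We also need a geometric Northcott property; see \cite{GV} for the polarized case.

\begin{lemme}\label{north}
Let $f$ be loxodromic, $D\in K\setminus\{4\}$, and let $p\in\cM_D(K)$ be nonconstant and not periodic. Then $p$ escapes at some place of $K$.
\end{lemme}

\begin{proof}
Suppose not. By Lemma~\ref{trop}, $D$ is nonconstant. By Lemma~\ref{green}, the forward orbit of $p$ lies in a finite dimensional complex subspace of $K^3$. Its Zariski closure there has positive dimension, and $f$ permutes the components of maximal dimension. So an iterate of $f$ maps one of them, $Y$, dominantly to itself.

Choose $k>\dim Y$ very general points of the curve. The values $D_1,\dots,D_k$ of $D$ at these points are algebraically independent over $\Q$. Evaluation gives an equivariant map $Y\to\prod\cM_{D_i}$ that is not dominant and has no constant coordinate. By Proposition~\ref{prod}, some isomorphism $\cM_{D_i}\to\cM_{D_j}$ with $i\ne j$ commutes with an iterate of $f$. The periodic points in $\cM_{D_j}$ are algebraic over $\Q(D_j)$ by (F2). Hence so is $\tau(\sqrt{D_i})$, where $\tau$ is the polynomial of a suitable iterate. This is a contradiction.
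\end{proof}

\section{Independence of the Green forms}\label{sec:indep}

Two pairs $(p,f)$ and $(p',f')$, each made of a point of $\A^3$ over some field and a loxodromic element, are \emph{equivalent} if some $\gamma\in\Gamma$ satisfies $\gamma(p)=p'$ and $\gamma\,\xi(f)=\xi(f')$. The same definition applies to morphisms with values in $\A^3$.

Fix $D\in K\setminus\{4\}$. For $p\in\cM_D$, let $T_p$ be the tangent space of $\A^3$ if $D$ is transcendental over $\Q$, and that of $\cM_D$ otherwise. In both cases $dp/dt\in T_p$ for $p\in\cM_D(K)$.

\begin{thm}\label{indep}
Let $(p_1,f_1),\dots,(p_k,f_k)$ be pairwise inequivalent, where $p_i\in\cM_D(K)$ escapes under $f_i$ at $w$. Then the following $K$-linear map is injective:
\[
\bigotimes_{i=1}^k(K\oplus T_{p_i})\to K_w,\qquad \bigotimes_i(c_i,\delta_i)\mapsto\prod_i\big(c_i+\omega_{f_i}(p_i)\cdot\delta_i\big).
\]
In particular, no nontrivial complex linear combination of the forms $p_i^*\omega_{f_i}$ lies in $K\,dt$.
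\end{thm}

Write $E(p,\Theta)$ for the image of a tensor $\Theta$ at $p=(p_1,\dots,p_k)$. Let $\Omega$ be the completed algebraic closure of $K_w$. We assume that the $f_i$ are positive words.

\subsection{Two lemmas}
The first lemma is the functional version of the theorem. An analytic germ on $\cM_D^k(\Omega)$ is called algebraic if it is algebraic over the function field.

\begin{lemme}\label{func}
Let $\Theta(p)\in\bigotimes(\Omega\oplus T_{p_i})$ be an algebraic germ at a point of $(\cB^*)^k$. If $E(p,\Theta(p))$ vanishes identically, so does $\Theta$.
\end{lemme}

\begin{proof}
Let first $k=1$, and drop the index. Let $\cF=\Omega(\cM_D)$. Let $\cF_1$ be the field generated over $\cF$ by the coefficients of $\omega_f$, inside the fraction field of the analytic functions on $\cB$. It is stable under $f^*$, because $f^*\omega_f=\lambda\omega_f$. The algebraic closure of $\cF$ in $\cF_1$ is finite over $\cF$ and stable under $f^*$, so it equals $\cF$ by Proposition~\ref{prod}(2). Hence $\cF_1$ is linearly disjoint from the algebraic extensions of $\cF$. If a nonzero $\Theta$ exists, we can therefore find one with coefficients in $\cF$.

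The $f$-invariant subspace $\Lambda=\{\delta\in\cF^3:\omega_f\cdot\delta\in\cF\}$ is then nonzero, and so is $\Lambda_0=\Lambda\cap\ker d\kappa$ if $D$ is algebraic. If $\dim\Lambda_0=1$, it defines an invariant foliation. If $\dim\Lambda_0=2$, then $\omega_f$ restricts to a nonzero rational form on $\cM_D$, whose kernel is an invariant foliation. So $\Lambda_0=0$ by Lemma~\ref{fol}(1). Thus $D$ is transcendental and $\Lambda$ contains a unique $\delta$ with $d\kappa\cdot\delta=1$. This section is invariant, against Lemma~\ref{fol}(2).

For $k>1$, contract the last $k-1$ factors of $\Theta$ with the covectors $1\oplus\omega_{f_i}(p_i)$. For fixed $p_2,\dots,p_k$, the result is algebraic in $p_1$, so it vanishes by the case $k=1$. Now fix $p_1$ and apply the induction hypothesis to each component of $\Theta$ in a basis of $\Omega\oplus T_{p_1}$.
\end{proof}

The second lemma is a form of Xie's algebraicity criterion \cite{Xie2}; we include the proof. For $q\in K^m$, let $\deg q$ be the degree of the common polar divisor of its coordinates, and let $\ord_wq$ be the minimum of their orders at $w$.

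\begin{lemme}\label{mahler}
Let $W\subset\A^m_K$ be irreducible of dimension $d\geq1$, and let $(q_n)$ be a Zariski dense sequence in $W(K)$. Suppose that $\deg q_n\le c_1N_n$ and $\ord_wq_n\ge c_2N_n$, with $c_1,c_2>0$ and $N_n\to\infty$. Let $E\in K[[X_1,\dots,X_m]]$ converge $w$-adically on a polydisc centered at $0$, and vanish at $q_n$ for large $n$. Then $E$ vanishes on a nonempty open subset of $W(\Omega)$ inside this polydisc.
\end{lemme}

\begin{proof}
Let $I$ be the ideal of $W$ and $\mathfrak m=(X_1,\dots,X_m)$. If the conclusion fails, the analytic germ $W\cap\{E=0\}$ at $0$ has dimension less than $d$. So $K[[X]]/(I,E,\mathfrak m^T)$ has dimension $O(T^{d-1})$ over $K$. On the other hand, the polynomials of degree at most $e$ span a space of dimension at least $\binom{e+d}{d}$ modulo $I$.

Fix an integer $a>c_1/c_2$. For large $e$ there is then a polynomial $P\notin I$ of degree at most $e$ such that $P\equiv QE+E'$ modulo $I$, where $Q$ is a polynomial and $E'$ is a convergent series of order at least $ae$. As $n\to\infty$,
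\[
\ord_wP(q_n)\ge aec_2N_n-O(1),\qquad\deg P(q_n)\le ec_1N_n+O(1).
\]
Hence $P(q_n)=0$ for large $n$. This contradicts the density of the sequence.
\end{proof}

\subsection{Proof of Theorem \ref{indep}}
Suppose that $E(p,\Theta)=0$ with $\Theta\ne0$. Let $\mathbf T=(K\oplus K^3)^{\otimes k}$, viewed as an affine space, and let $\lambda_i$ be the spectral radius of $\bar f_i$. Let $F_i$ be the automorphism of $\cM_D^k\times\mathbf T$ that acts by $f_i$ on the $i$-th point $p_i$, and by $1\oplus\lambda_i^{-1}(df_i)_{p_i}$ on the $i$-th tensor factor. The $F_i$ commute, and they preserve $E$ and the condition $\Theta\in\bigotimes(K\oplus T_{p_i})$. For $n\in\N^k$, put $F^n=\prod F_i^{n_i}$ and $q_n=F^n(p,\Theta)$. Then $E(q_n)=0$.

\emph{Step 1: an invariant subvariety.} For $c\geq\max\log\lambda_i$, the set
\[
\cN_c=\{n\in\N^k:|n_i\log\lambda_i-n_j\log\lambda_j|\le c\text{ for all }i,j\}
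\]
is infinite. Let $W_c$ be the Zariski closure of $\{q_n:n\in\cN_c\}$. Choose $c$ so that $\dim W_c$ is maximal, and a component $W$ of $W_c$ of this dimension, which is positive. The points $q_n$, $n\in\cN_c$, that lie in $W$ are dense in $W$. In particular $W$ is geometrically irreducible.

For each $e\in\cN_c$, the variety $F^e(W)$ is one of the finitely many components of $W_{2c}$. So $F^e(W)=F^{e'}(W)$ for some $e,e'$ such that $e-e'$ has positive entries. The closure of the projection of $W$ to $\cM_D^k$ is thus invariant under a product of positive powers of the $f_i$. No coordinate is constant on it, since each $p_i$ has an infinite orbit.

If this closure were not $\cM_D^k$, Proposition~\ref{prod} and (F1) would give $\gamma\in\Gamma$, $i\neq j$ and $n$ with $\gamma\,\xi(f_i)=\xi(f_j)$ and $\gamma f_i^{n_i}p_i=f_j^{n_j}p_j$. The element $f_j^{-n_j}\gamma f_i^{n_i}$ would make two pairs equivalent. So $W$ dominates $\cM_D^k$.

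\emph{Step 2: the relation spreads over $W$.} For $n\in\cN_c$, put $N_n=\lambda_1^{n_1}$. The polynomial map $f_i^{n_i}$ has degree $O(\lambda_i^{n_i})$, by the formulas for $L$ and $R$. So $\deg q_n=O(N_n)$. Since $p_i$ escapes, the functions $u_i$, $v_i$ and $\zeta_i-1$ of \S\ref{sub:form} have order at least $c_2N_n$ at $q_n$, for some $c_2>0$ and all large $n$. The same holds for the entries of $u_1^a\Theta$ if the integer $a$ is large.

These functions embed a dense open subset of $W$ in an affine space. In these coordinates, $E$ times a suitable monomial in the $u_i,v_i$ is a convergent power series over $K$. By Lemma~\ref{mahler}, $E$ vanishes on a nonempty open subset of $W(\Omega)$ lying over $(\cB^*)^k$.

\emph{Step 3.} At a general point of this open set, $\Theta\neq0$ and the projection $W\to\cM_D^k$ is smooth. Cutting $W$ by a general linear subspace through the point gives an algebraic germ of section $p\mapsto\Theta(p)$. It is nonzero and satisfies $E(p,\Theta(p))=0$. This contradicts Lemma~\ref{func}. \qed

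\section{Points of small height}\label{sec:small}

\subsection{Equidistribution}
Consider functions defined on an affine space at all places of $\Q$, and define $b$ as in \S\ref{sec:green}. Call such a function \emph{admissible} if, for each $\epsilon>0$, it differs by at most $\epsilon b$ at all places from a function
\[
c\log\max(1,|P_1|,\dots,|P_m|),
\]
where $c\in\Q_{>0}$ and the $P_j$ are polynomials with integer coefficients. The displayed function is the Green function of a nef model divisor, and $b$ is that of a boundary divisor. So an admissible function is the Green function of a strongly nef adelic divisor in the sense of \cite{YZ}; see also \cite[\S2]{Ab1}.

Admissible functions are stable under positive linear combinations, maxima, and limits with error $\epsilon b$. By Lemma~\ref{green}, $G_f$ is admissible. The Euclidean norm of a tuple of nonnegative admissible functions is admissible too, since on the positive orthant the norm is a limit of maxima of positive linear forms.

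Let $h_f\ge0$ be the height attached to $G_f$, that is the normalized sum of its values over all places. It vanishes at periodic points.

In this section $Z$ is a smooth irreducible quasiprojective variety of dimension $d\ge1$ over a number field contained in $\C$. A sequence in $Z(\Qb)$ is \emph{generic} if every proper subvariety contains only finitely many of its terms. We say that a nonnegative function on $Z(\Qb)$ \emph{has small points} if it tends to $0$ along a generic sequence. As there are countably many subvarieties over $\Qb$, this means that for each $\epsilon>0$ it is at most $\epsilon$ on a Zariski dense set.

\begin{thm}[{\cite[Theorems 5.3.3 and 5.4.3]{YZ}}]\label{equi}
Let $G\geq0$ be the pullback of an admissible function by a morphism from $Z$ to an affine space. Suppose that the associated height tends to $0$ along a generic sequence, and that the measure $(dd^cG)^d$ on $Z(\C)$ is nonzero. Then the Galois orbits of the sequence equidistribute towards a positive multiple of this measure.
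\end{thm}

In that case the averages of $G$ over the Galois orbits tend to $0$, so the measure is carried by $\{G=0\}$.

For the rest of the section, fix loxodromic elements $f_0,\dots,f_d$ and morphisms $p_0,\dots,p_d\colon Z\to\A^3$ over $\Qb$. Assume that $D=\kappa\circ p_i$ does not depend on $i$ and is not identically $4$. Put $G_i=G_{f_i}\circ p_i$ and $h=\sum h_{f_i}\circ p_i$.

\begin{lemme}\label{linear}
Suppose that $h$ has small points. Let $U\subset Z(\C)$ be a connected open set on which all the $G_i$ are pluriharmonic. Suppose that at some point of $U$ the $G_i$ are not all zero and the $\partial G_i$ span the cotangent space. Then $G_0,\dots,G_d$ are linearly dependent over $\R$ on $U$.
\end{lemme}

\begin{proof}
Let $G=(\sum G_i^2)^{1/2}$. Either $(dd^cG)^d=0$ or Theorem~\ref{equi} applies; in both cases $(dd^cG)^d$ vanishes on $\{G>0\}$. On a small ball around the given point, write $(G_0,\dots,G_d)=\operatorname{Re}\Phi$, where $\Phi$ is a holomorphic immersion into $\C^{d+1}$. The Hessian of the Euclidean norm is semipositive and its kernel is the radial line. So the Levi form of $G$ is degenerate at $q$ exactly when $\operatorname{Re}\Phi(q)$ lies in the image of $d\Phi_q$.

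Let $\nu(q)$ be a nonvanishing holomorphic conormal vector of the immersion. We get $\nu(q)\cdot(\Phi(q)+\overline{\Phi(q)})=0$ for all $q$. By polarization, $\nu(q)\cdot(\Phi(q)+\overline{\Phi(q')})=0$ for all $q,q'$. Fixing $q$, we see that the image of $\Phi$ is open in an affine hyperplane with conormal $\overline{\nu(q)}$. Hence $\nu$ is everywhere proportional to a fixed real vector $a\ne0$, and $\sum a_iG_i=0$ on the ball. The relation extends to $U$ by analyticity.
\end{proof}

\subsection{Curves}

\begin{prop}\label{curves}
Let $Z$ be an affine curve. Suppose that, for $i=0,1$, the morphism $p_i$ is nonconstant and not $f_i$-periodic. If $h$ has small points, then $(p_0,f_0)$ and $(p_1,f_1)$ are equivalent.
\end{prop}

\begin{proof}
By Lemmas \ref{north} and \ref{compare}, $G_0$ and $G_1$ are nonconstant. A nonnegative harmonic function on an affine curve is constant, so both Laplacians are nonzero. By Theorem~\ref{equi}, $G_0-cG_1$ is harmonic on $Z(\C)$ for some $c>0$.

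Let $w$ be a place where $p_0$ escapes. On a punctured disc around $w$, the function $G_0$ is positive, harmonic and nonconstant, and so $G_1$ is harmonic there. Lemma~\ref{linear} gives $G_1=aG_0$ on this punctured disc, with $a\ge0$.

Suppose that $a=0$. Then $p_0^*\omega_{f_0}=2\partial(G_0-cG_1)$ near $w$. The right side is a rational form, because $G_0-cG_1$ is harmonic with at most logarithmic growth at the punctures. This contradicts Theorem~\ref{indep} with $k=1$.

So $a>0$. By Lemma~\ref{compare}, $p_1$ escapes at $w$ and $p_1^*\omega_{f_1}=a\,p_0^*\omega_{f_0}$. The pairs are equivalent by Theorem~\ref{indep} with $k=2$.
\end{proof}

\subsection{Higher dimension}

\begin{prop}\label{higher}
Suppose that the $d+1$ pairs $(p_i,f_i)$ are pairwise inequivalent, and that:
\begin{enumerate}[label=(\alph*)]
\item through a very general point of $Z(\C)$ passes an irreducible curve on which $D$ is constant, and which has a branch along which all the $p_i$ are unbounded;
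\item there are $1$-forms $\theta_1,\dots,\theta_d$ on $\A^3$ with $p_1^*\theta_1\wedge\dots\wedge p_d^*\theta_d\ne0$.
\end{enumerate}
Then $h$ does not have small points.
\end{prop}

\begin{proof}
At a very general point of $Z(\C)$, the form in (b) is nonzero, the value of $D$ is not $4$, and this value is transcendental unless $D$ is constant. Since $\Gamma$ is countable, the pairs remain inequivalent at this point. Let $C$ be a curve through it as in (a), let $K=\C(C)$, and let $w$ be the given branch. By Lemma~\ref{trop}, all the $p_i|_C$ escape at $w$.

Let $\partial_1,\dots,\partial_d$ be a basis of $TZ$ at the generic point of $C$. Then $dp_i(\partial_j)\in T_{p_i}$, and the tensor
\[
\sum_{\sigma\in\mathfrak S_d}\operatorname{sgn}(\sigma)\bigotimes_{i=1}^d dp_i(\partial_{\sigma(i)})
\]
is nonzero by (b). By Theorem~\ref{indep}, $\det\big(\omega_{f_i}(p_i)\cdot dp_i(\partial_j)\big)_{1\le i,j\le d}\ne0$. By Lemma~\ref{compare}, at the points of $C$ close to $w$ all the $G_i$ are positive and $\partial G_1,\dots,\partial G_d$ span the cotangent space of $Z$.

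If $h$ had small points, Lemma~\ref{linear} would give a nontrivial relation $\sum a_iG_i=0$ along this branch. Then $\sum a_i\,p_i^*\omega_{f_i}=0$ on $C$, against Theorem~\ref{indep}.
\end{proof}

\section{Proof of Theorem \ref{A}}\label{sec:A}

Let $\Sigma=\Per(f)\cap\Per(g)$. It is a countable union of varieties over $\Qb$. So, if it is dense in a variety defined over $\Qb$, its algebraic points are dense there too, and they have height zero. The theorem is a tautology when $Z$ is a point, and we assume that $d=\dim Z\ge1$.

\subsection{Condition (1) is necessary}
Suppose that $r(Z)>d$. Among $f^{\pm1},g^{\pm1}$ choose $f_0,\dots,f_d$, with no iterate in $\Gamma_Z$, whose attracting points lie in distinct $\Gamma_Z$-orbits. Let each $p_i$ be the inclusion of the smooth locus of $Z$. The pairs $(p_i,f_i)$ are pairwise inequivalent. If $d=1$, apply Proposition~\ref{curves}. If $d\ge2$, apply Proposition~\ref{higher}: condition (b) is clear, and (a) holds because the fibers of $\kappa|_Z$ are affine of positive dimension. In both cases $\sum h_{f_i}$ does not have small points. This proves the last assertion of the theorem and the necessity of (1).

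\subsection{Condition (2) is necessary}
Let $Z$ be a curve with $Z\cap\Sigma$ infinite, and suppose that $f$ has no iterate in $\Gamma_Z$. By (1), some $\iota\in\Gamma_Z$ reverses $f$. Assume that no reflection reverses $f$.

Let $H\subset\Gamma$ be the stabilizer of $\{\xi(f),\xi(f^{-1})\}$. It contains $\langle f\rangle$ with finite index, so it preserves $\Per(f)$. Its image in $\PGL_2(\Z)$ is infinite dihedral, so the elements reversing $f$ form finitely many conjugacy classes in $H$. By (F4), each of these elements has finitely many fixed points on every $\cM_D$. In particular $\kappa$ is nonconstant on $Z$.

Let $a\in Z\cap\Per(f)$, and let $H_a$ be its stabilizer in $H$. The image $\bar H_a$ is infinite dihedral, so it has two conjugacy classes of involutions. Choose $\sigma_a\in H_a$ reversing $f$ such that
\begin{equation}\label{nonconj}
\bar\sigma_a\text{ is not conjugate to }\bar\iota\text{ in }\bar H_a .
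\end{equation}
For infinitely many $a$ we have $\sigma_a=\gamma_a\sigma\gamma_a^{-1}$, with $\gamma_a\in H$ and a fixed $\sigma$. The pairs $(a,\gamma_a^{-1}a)$ consist of periodic points and lie in
\[
\{(p,q)\in Z\times\Fix(\sigma):\kappa(p)=\kappa(q)\},
\]
which has dimension one. So infinitely many of them lie on one irreducible curve $C$, defined over $\Qb$, whose first projection dominates $Z$.

The two projections $p,q\colon C\to\A^3$ are nonconstant, and $p$ is not $f$-periodic. Nor is $q$: otherwise infinitely many points $a$ would have $H$-orbits of bounded size, and an iterate of $f$ would fix $Z$ pointwise. By Proposition~\ref{curves}, $q=\gamma\circ p$ on $C$ for some $\gamma\in H$.

Now $\gamma^{-1}\sigma\gamma$ and $\iota$ both lie in $\Gamma_Z$ and reverse $f$. Since $f$ has no iterate in $\Gamma_Z$, they have the same image in $\PGL_2(\Z)$ by (F3). For one of our pairs on $C$, the element $\gamma_a\gamma$ fixes $a$ and conjugates $\gamma^{-1}\sigma\gamma$ to $\sigma_a$. This contradicts \eqref{nonconj}.

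\subsection{Construction of common periodic points}
The idea of the next lemma is that of \cite[Proposition 7.1]{DF}. Note that the reflection need not fix the curve.

\begin{lemme}\label{exist}
Let $C\not\subset\cM_4$ be an irreducible complex curve and let $f$ be loxodromic. If $f$ is reversed by an element $\iota\in\Gamma_C$ and also by some reflection $\sigma\in\Gamma$, then $C\cap\Per(f)$ is infinite.
\end{lemme}

\begin{proof}
We may assume that $f$ is a positive word and that the generic point $p$ of $C$ is not periodic. By Lemma~\ref{north}, $p$ escapes at some place. After multiplying $\sigma$ by a sign change, it is conjugate to $s_z$ or to a transposition. It then fixes pointwise a surface $\{P=0\}$, where $P$ is a $\Gamma$-translate of $2z-xy$ or of $x-y$. This polynomial is nonconstant on every Markov surface.

A zero of $P\circ f^n$ on $C$ is fixed by $\iota$ and by $f^{-n}\sigma f^n$. For large $n$ these two elements reverse $f$ and have distinct images, so the zero is $f$-periodic by (F3). Suppose that $C\cap\Per(f)$ is finite. Then the forms $d\log P(f^np)$ have at most simple poles, in a fixed finite subset of the smooth completion of $C$. They lie in a finite dimensional space of rational forms. By Lemma~\ref{dlog}, so does $p^*\omega_f$, against Theorem~\ref{indep}.
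\end{proof}

Assume now that $Z$ satisfies (1) and (2). Since $r(\A^3)=4$, it is a curve or a surface. Note that if an element of $\Gamma_Z$ sends $\xi(f)$ to $\xi(g)$ or $\xi(g^{-1})$, it conjugates an iterate of $f$ to an iterate of $g$. In that case
\begin{equation}\label{same}
Z\cap\Per(f)=Z\cap\Per(g).
\end{equation}

Let $Z$ be a curve. By Lemma~\ref{exist}, both $Z\cap\Per(f)$ and $Z\cap\Per(g)$ are infinite. Either one of them is all of $Z$, or the four points $\xi(f^{\pm1}),\xi(g^{\pm1})$ lie in one orbit and \eqref{same} holds. So $Z\cap\Sigma$ is infinite.

Let $Z$ be a surface. By (F2), $\Gamma_Z$ has no loxodromic element, so the four points lie in at most two orbits. In particular $\Gamma_Z\ne1$, and $\kappa$ is nonconstant on $Z$ by (F1). Because $\xi(f^{-1})$ and $\xi(g^{-1})$ are the Galois conjugates of $\xi(f)$ and $\xi(g)$, there are two cases.

\emph{Case 1: $\Gamma_Z$ reverses both $f$ and $g$.} The reversing elements are reflections by (F4). By Lemma~\ref{exist}, $Z\cap\cM_D$ has infinitely many $f$-periodic points for a transcendental $D$. As $Z\cap\Fix(f^n)$ is defined over $\Qb$, each of these points lies on an irreducible curve in $Z\cap\Per(f)$ on which $\kappa$ is nonconstant. There are therefore infinitely many such curves. Each has infinitely many $g$-periodic points, again by Lemma~\ref{exist}. So $\Sigma$ is dense in $Z$.

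\emph{Case 2: \eqref{same} holds.} We must show that $Z\cap\Per(f)$ is dense. Each surface in Lemma~\ref{fixed}(1) cuts on $\cM_4$ the image of a nonempty finite union of one-dimensional torsion cosets of $\G_m^2$. So $Z$ contains infinitely many smooth points $q$ of $\cM_4$ that are images of torsion points. We claim that each such $q$ is a limit of points of $(Z\cap\Per(f))\setminus\cM_4$. The Zariski closure of this set then meets $\cM_4$ in infinitely many points and has no component in $\cM_4$, so it is $Z$.

On $\cM_4$, the point $q$ is a saddle periodic point of $f$. The linear dynamics on the compact torus gives it a transverse homoclinic point. So $q$ belongs to a horseshoe $\Lambda$ of an iterate of $f$, contained in the smooth locus. Hyperbolic sets move holomorphically (see \cite{Jon}): for $D$ in a disc around $4$ there is a map $(a,D)\mapsto a(D)\in\cM_D$, $a\in\Lambda$, which is continuous, holomorphic in $D$ and equivariant, with $a(4)=a$.

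Let $P$ be an equation of $Z$. If $P(q(D))\equiv0$, the claim holds. Otherwise, note that the local stable manifold of $q$ has irrational slope in $\G_m^2$, so it meets $Z$ only at $q$. Points of $\Lambda$ on this manifold accumulate at $q$, and periodic points are dense in $\Lambda$. Hence there are periodic points $a_j\in\Lambda\setminus Z$ converging to $q$. By Hurwitz's theorem, $P(a_j(D))$ has a zero $D_j\to4$, and $D_j\ne4$ since $a_j\notin Z$. The points $a_j(D_j)$ prove the claim, and Theorem~\ref{A} follows. \qed

\begin{proof}[Proof of Corollary \ref{B}]
Let $Z\neq\cM_4$ be one of the finitely many components of the closure of $\Sigma$. If $Z$ were a surface, $\Gamma_Z$ would contain a reflection reversing $f$, or an element conjugating an iterate of $f$ to an iterate of $g$. So $Z$ is a curve or a point, and $\Gamma_Z$ contains iterates of both $f$ and $g$ by Theorem~\ref{A}.
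\end{proof}

The corollary applies for instance to $f=LR^2L^3R^4$ and $g=LR^2L^3R^5$. The continued fractions of their four fixed points have periods $(1,2,3,4)$, $(1,2,3,5)$ and the reversed sequences. These are distinct up to cyclic permutation, so the four points lie in distinct $\PGL_2(\Z)$-orbits.

\section{For a fixed parameter $D$}\label{sec:C}

\begin{proof}[Proof of Theorem \ref{Cthm}]
Let $\Pi$ be exceptional and $D\ne4$. Then $\Pi\cap\cM_D$ is a $\Gamma$-translate of a conic, $\Gamma_\Pi$ contains a reflection reversing $f$, and \eqref{same} holds for $\Pi$. Lemma~\ref{exist} gives (1). Hence $\Pi$ is a component of the proper subvariety $\overline\Sigma$, and there are finitely many exceptional surfaces.

By Lemma~\ref{fixed}(2), a curve $C\subset\cM_D$ with $r(C)\le1$ lies in an exceptional surface. If $D\ne4$ is algebraic, apply Theorem~\ref{A} to the components of the closure of $\Sigma\cap\cM_D$. Since $r(\cM_D)=4$, only finitely many points of $\Sigma\cap\cM_D$ lie outside the exceptional surfaces. So in proving (2) we may discard finitely many algebraic parameters.

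After doing so, the components of $\overline\Sigma$ of dimension at most one contribute a bounded number of points to each $\cM_D$. It remains to treat a two-dimensional component $S\ne\cM_4$ that is not exceptional. On $S$ the function $\kappa$ is nonconstant. Moreover $r(S)=2$, for otherwise all the curves $S\cap\cM_D$ with $D\neq4$ would lie in exceptional surfaces. Choose $\phi,\phi'\in\{f^{\pm1},g^{\pm1}\}$ whose attracting points lie in distinct $\Gamma_S$-orbits.

As usual for uniform bounds (see \cite{AZ}), we pass to a fibered power. Let $Z$ be a component of $S\times_{\A^1}S$, with projections $p,q$. Since $\kappa|_S$ is flat, $Z$ has dimension three and both projections dominate $S$. The four pairs
\[
(q,\phi'),\quad(p,\phi),\quad(p,\phi'),\quad(q,\phi)
\]
are pairwise inequivalent, because $q=\gamma\circ p$ would force $\dim Z=2$. Condition (b) of Proposition~\ref{higher} holds, since $p$ has rank two and $q$ is nonconstant on its fibers. For (a), a general point of $Z$ lies in a product $C_1\times C_2\subset Z$ of two curves of $S\cap\cM_D$. In the product of their completions, join this point by an irreducible curve to a pair of points at infinity. So Proposition~\ref{higher} applies to the smooth locus of every $Z$.

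Let $\Sigma_D=\Sigma\cap S\cap\cM_D$. We have shown that the Zariski closure $Y\subset\A^6$ of $\bigcup_D\Sigma_D\times\Sigma_D$, which is defined over $\Qb$, has dimension at most two. Outside finitely many algebraic parameters, the fiber $Y_D$ has dimension at most one. By B\'ezout's theorem, the sum of the degrees of its components is at most a constant $B_S$.

If $\#\Sigma_D>B_S$, there is $a\in\Sigma_D$ such that $\{a\}\times\A^3$ contains no component of $Y_D$. A general hyperplane containing $\{a\}\times\A^3$ then meets $Y_D$ in at most $B_S$ points, although this intersection contains $\{a\}\times\Sigma_D$. Hence $\#\Sigma_D\le B_S$, which proves (2).
\end{proof}

\begin{ex}\label{example}
Define $s_x$ and $s_y$ like $s_z$, and let
\[
f=s_z\circ(s_xs_ys_zs_ys_x),\qquad g=L^4fL^{-4}.
\]
In the hyperbolic plane, $f$ is the product of the reflections in two disjoint edges of the Farey tessellation with no common endpoint. So $f$ is loxodromic and is reversed by $s_z$. The map $(x,y,z)\mapsto(-x,y,z-xy)$ differs from $s_z$ by a sign change, so it also reverses $f$, and it fixes $\{x=0\}$ pointwise. The map $L^4$ fixes this plane pointwise as well, since $L(0,y,z)=(0,z,-y)$. Thus $\{x=0\}$ is exceptional.

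The parabolic element $L^4$ does not preserve $\{\xi(f),\xi(f^{-1})\}$, so $f$ and $g$ have no common iterate. Yet they have infinitely many common periodic points on every Markov surface.
\end{ex}

\end{document}
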